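\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,tikz-cd}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\Prob{\mathbb{P}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cP{\mathcal{P}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\fS{\mathfrak{S}}
\newcommand\Poly{\mathrm{Poly}}
\newcommand\bias{\operatorname{bias}}

\begin{document}

\title[Quasipolynomial inverse theorem in bounded torsion]{A quasipolynomial inverse theorem for the Gowers uniformity norms on finite abelian groups of bounded torsion}
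\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite abelian group with $mG=0$, and let $f\colon G\to\C$ be a $1$-bounded function whose $U^{k+1}$ norm is at least $\delta$. We show that $f$ has correlation at least $\exp(-(2+\log\frac1\delta)^{C(k,m)})$ with a polynomial phase of degree at most $k$ on $G$ itself. The integer $m$ is arbitrary; it need not be square-free and may have small prime factors. The main new tool decomposes a system of $r$ polynomials into $r^{O(1)}$ systems of bounded size obeying the same local relations, and so converts certain qualitative theorems into theorems with polynomial bounds. It also shows that a polynomial of bias $\delta$ on $G$ is a function of polylogarithmically many polynomials of lower degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Polynomials and uniformity norms}

An abelian group $G$ is \emph{$m$-torsion} if $mG=0$. We write $\T=\R/\Z$, $e(\theta)=e^{2\pi i\theta}$ and $[n]=\{1,\dots,n\}$. Standard facts about the notions below are collected in Appendix \ref{app-basic}, and the results that we quote are stated in Appendix \ref{app-quoted}.

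\begin{definition}[Polynomials and Gowers norms]
For a map $P$ between abelian groups, put $\partial_hP(x)=P(x+h)-P(x)$. The map has \emph{degree at most $d$} if $\partial_{h_1}\cdots\partial_{h_{d+1}}P=0$ for all $h_i$. In that case $\nabla^dP(h_1,\dots,h_d)=\partial_{h_1}\cdots\partial_{h_d}P$ is a symmetric multilinear map. The group of maps $G\to\T$ of degree at most $d$ is $\Poly_{\le d}(G)$.

For $G$ finite and $f\colon G\to\C$, put $\Delta_hf(x)=f(x+h)\overline{f(x)}$ and
\[
\|f\|_{U^k(G)}^{2^k}=\E_{x,h_1,\dots,h_k\in G}\,\Delta_{h_1}\cdots\Delta_{h_k}f(x).
\]
\end{definition}

The inverse problem asks for a description of the $1$-bounded functions of large $U^{k+1}$ norm. On $\F_p^n$ they correlate with $e(P)$ for some $P$ of degree at most $k$, by work of Bergelson, Tao and Ziegler \cite{btz,tz}. Jamneshan, Shalom and Tao \cite{jst1} treated all $m$-torsion groups. Their polynomial has either a larger degree $C(k,m)$, or degree $k$ on an extension of $G$, and they asked whether degree $k$ on $G$ is possible. This was shown for square-free $m$ by Candela, Gonz\'alez-S\'anchez and Szegedy \cite{cgss1}, and for all $m$ in \cite{jst2}. An inverse theorem with nilsequences on all finite abelian groups was then proved in \cite{cgss2}. All these arguments are infinitary and give no bounds.

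We list the quantitative results closest to ours.
\begin{itemize}
\item Polynomial bounds for $U^3(\F_p^n)$ follow from Marton's conjecture, proved by Gowers, Green, Manners and Tao \cite{ggmt}. Green and Peluse \cite{gp} obtained polynomial bounds for $U^4(\F_p^n)$.
\item For $U^{k+1}(\F_p^n)$ with $p>k$, Mili\'cevi\'c \cite{mil-qp} proved quasipolynomial bounds, improving on his work with Gowers \cite{gm}.
\item In low characteristic, Tidor \cite{tidor} treated $U^4$, and Mili\'cevi\'c treated $U^5$ and $U^6$ on $\F_2^n$ \cite{mil-56} and $U^4$ on $(\Z/2^d\Z)^n$ \cite{mil-u4}.
\end{itemize}
We know of no bound in the literature for $U^{k+1}((\Z/4\Z)^n)$ once $k\ge4$. Groups of this kind have a difficulty that vector spaces do not. The exact roots property used in \cite{tz} fails on them \cite{jst2}, so there is no evident way to return from an extension of $G$ to $G$ without raising the degree.

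\subsection{New results}

Our main result gives the optimal degree and a quasipolynomial bound for all $k$ and $m$.

\begin{theorem}[Quasipolynomial inverse theorem]\label{main}
For all $k,m\ge1$ there is $C=C(k,m)$ with the following property. Let $r\ge2$, let $G$ be a finite $m$-torsion abelian group, and let $f\colon G\to\C$ be $1$-bounded with $\|f\|_{U^{k+1}(G)}\ge e^{-r}$. Then there is $P\in\Poly_{\le k}(G)$ with
\[
|\E_{x\in G}f(x)e(-P(x))|\ge\exp(-r^C).
\]
\end{theorem}

From now on $r\ge 2$, and implied constants may depend on degrees, orders and moduli, but never on $r$ or on the size of a group. The return from an extension rests on an exact structure theorem for biased polynomials.

\begin{theorem}[Bias implies low rank]\label{rank}
Let $d\geq1$, let $G$ be a finite $m$-torsion abelian group, and let $P\in\Poly_{\le d}(G)$ satisfy $\|e(P)\|_{U^d(G)}\ge e^{-r}$. Then $P$ is a sum of $r^{O(1)}$ elements of $\Poly_{\le d}(G)$, each of which is a function of $O(1)$ elements of $\Poly_{\le d-1}(G)$.
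\end{theorem}

The hypothesis holds in particular when $|\E\, e(P)|\ge e^{-r}$. Qualitative results of this type on vector spaces are due to Green and Tao \cite{gt-poly}, Kaufman and Lovett \cite{kl}, and Tao and Ziegler \cite{tz}.

\begin{theorem}[Descent from an extension]\label{descent}
Let $G=\bigoplus_{i=1}^n\Z/m_i\Z$ with all $m_i$ dividing $q$, and let $\pi\colon(\Z/q\Z)^n\to G$ be the reduction map. Let $f\colon G\to\C$ be $1$-bounded, and suppose that $|\E_x f(\pi x)e(-P(x))|\ge e^{-r}$ for some $P\in\Poly_{\le k}((\Z/q\Z)^n)$. Then $|\E\, fe(-Q)|\ge\exp(-r^{O(1)})$ for some $Q\in\Poly_{\le k}(G)$.
\end{theorem}

Polynomials on the extension are produced from multilinear forms.

\begin{definition}[Forms]
A \emph{$k$-form mod $N$} is a multilinear map $T\colon(\Z^n)^k\to\Z/N\Z$. We identify $\Z/N\Z$ with $\frac1N\Z/\Z$ when we write $e(T)$, and we regard $T$ as defined on $(\Z/q\Z)^n$ whenever $N$ divides $q$. A \emph{product} is a form $a(h_I)b(h_{[k]\setminus I})$, where $a,b$ are forms mod $N$ and $\emptyset\ne I\ne[k]$. The \emph{rank} of $T$ is the least number of products with sum $T$. The symmetric group $\fS_k$ acts on forms by permuting the slots. Finally, for any multilinear $T\colon G^k\to\T$,
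\[
\Lambda(f,T)=\E_{x,h}\,\Delta_{h_1}\cdots\Delta_{h_k}f(x)\,e(-T(h)),\qquad \bias(T)=\Lambda(1,T).
\]
\end{definition}

\begin{theorem}[Symmetrization]\label{sym}
Let $k\ge2$ and $N\mid q$, and let $T$ be a $k$-form mod $N$. Assume one of the following.
\begin{itemize}
\item[(i)] $k$ is odd, and $gT-T$ has rank at most $r$ for all $g\in\fS_k$.
\item[(ii)] $\Lambda(f,T)\ge e^{-r}$ for some $1$-bounded $f$ on $(\Z/q\Z)^n$.
\end{itemize}
Then $T$ is the sum of a symmetric form and a form of rank $r^{O(1)}$, both mod $N$.
\end{theorem}

An example of Mili\'cevi\'c \cite{mil-sym} shows that the parity assumption in (i) cannot simply be dropped. Thus (ii) must use more about $f$ than the approximate symmetry which $f$ forces on $T$.

\begin{figure}[ht]
\centering
\begin{tikzcd}[column sep=small]
{\substack{\text{decomposition}\\ \text{Thm.~\ref{dec}}}} \arrow[r,shift left] \arrow[d]
& {\substack{\text{bias implies rank}\\ \text{Thm.~\ref{rank}}}} \arrow[l,shift left] \arrow[r]
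& {\substack{\text{descent}\\ \text{Thm.~\ref{descent}}}} \arrow[d]\\
{\substack{\text{tame forms}\\ \text{Thm.~\ref{tame}}}} \arrow[r]
& {\substack{\text{symmetrization}\\ \text{Thm.~\ref{sym}}}} \arrow[r]
& {\substack{\text{inverse theorem}\\ \text{Thm.~\ref{main}}}}\\
& {\substack{\text{correlating forms}\\ \text{Prop.~\ref{stepA}}}} \arrow[u] \arrow[ur] &
\end{tikzcd}
\caption{The main implications. The first two statements in the top row are proved together, by induction on the degree.}
\label{fig}
\end{figure}

The proof is summarized in Figure \ref{fig}. Regularizing $r$ polynomials in the usual way, as in \cite{gt-poly,ah}, leads to very poor bounds, because each change in low degree forces one to regularize the high degrees again. Lampert and Ziegler \cite{lz} avoid this by working modulo an ideal. We avoid it differently. We do not ask for an equidistributed system, but only for a way of switching off most of the variables while preserving all relations of bounded size. For this it is enough to treat each degree once. The outcome is Theorem \ref{dec}, which reduces a problem of rank $r$ to $r^{O(1)}$ problems of bounded rank. The qualitative theorem of \cite{jst2} is then applied only at a fixed value of $\delta$. The other main input is Mili\'cevi\'c's theorem on Freiman multihomomorphisms of vector spaces \cite{mil-qp}.

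\subsection{Application: ergodic systems of bounded torsion groups}

It is shown in \cite{jst2} that ergodic systems of order $k$ for a group of bounded torsion have extensions generated by polynomials of degree at most $k$. Theorem \ref{main} has the following consequence, which gives a bound in the associated inverse theorem. Polynomials on systems and the Host--Kra seminorms are defined as in \cite{jst1}.

\begin{corollary}\label{ergodic}
Let $\Gamma$ be a countable $m$-torsion abelian group, let $\mathrm X$ be an ergodic $\Gamma$-system, and let $f$ be a $1$-bounded function with $\|f\|_{U^{k+1}(\mathrm X)}\ge e^{-r}$. Then there are an ergodic extension $\mathrm Y$ of $\mathrm X$ and $P\in\Poly_{\le k}(\mathrm Y)$ with $|\int_{\mathrm Y}fe(-P)|\ge\exp(-r^{O(1)})$.
\end{corollary}

\subsection{Limitations and open questions}

We do not obtain polynomial bounds. Also, our proof gives no value for the exponent $C(k,m)$, since it uses qualitative theorems and compactness at the bounded scale.

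\begin{question}
Can $r^C$ be replaced by $Cr$ in Theorem \ref{main}?
\end{question}

\begin{question}
Can one give an explicit exponent $C(k,m)$?
\end{question}

\section{Decomposing equivariant maps}\label{sec-dec}

In this section we prove the decomposition theorem. Fix a prime $p$, powers $q,Q$ of $p$, and integers $d\ge0$ and $\ell\ge\max(1,d(d+2))$. Implied constants may depend on all of these.

\begin{definition}[Frames and modules]
Let $\Omega$ be the additive group of $\ell\times n$ matrices over $\Z/q\Z$, which we call \emph{frames}. The ring $\cE$ of $\ell\times\ell$ matrices acts on $\Omega$ by left multiplication. A \emph{module of degree $d$} is a finite $Q$-torsion abelian group $U$ on which the multiplicative monoid of $\cE$ acts by endomorphisms, in such a way that $\alpha\mapsto\alpha u$ has degree at most $d$ on $(\cE,+)$ for each $u\in U$. A map $t\colon\Omega\to U$ is \emph{equivariant} if $t(\alpha\omega)=\alpha t(\omega)$ for all $\alpha,\omega$.
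\end{definition}

Submodules and quotients of a module of degree $d$ have degree $d$.

\begin{example}\label{ex}
Let $A$ be a fixed finite $q$-torsion abelian group. A frame $\omega$ defines the homomorphism $A^\ell\to A^n$ given by $a\mapsto a\omega$, and we write $\omega^*$ for the pullback. The tuples of $\T$-valued multilinear maps on $A^\ell$, of prescribed orders at most $d$, form a module of degree $d$. Each such tuple $\mathbf a$ on $A^n$ gives an equivariant map $\omega\mapsto\omega^*\mathbf a$. The group $\nabla^d\Poly_{\le d}(A^\ell)$ is also a module of degree $d$.
\end{example}

\begin{lemma}[Equivariant maps]\label{equiv}
Let $U$ be a module of degree $d$ and let $t\colon\Omega\to U$ be equivariant.
\begin{itemize}
\item[(i)] The map $t$ has degree at most $d$.
\item[(ii)] If the group $U$ has $r$ generators, then $t$ is a sum of $r$ equivariant maps, each taking $O(1)$ values.
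\item[(iii)] If $U$ is a quotient of a module $\tilde U$ of degree $d$ and $t$ takes $O(1)$ values, then $t$ has an equivariant lift to $\tilde U$ taking $O(1)$ values.
\item[(iv)] If $U$ is a module of tuples as in Example \ref{ex}, then $t(\omega)=\omega^*\mathbf a$ for some tuple $\mathbf a$ on $A^n$. If $U=\nabla^d\Poly_{\le d}(A^\ell)$, then $t(\omega)=\omega^*\nabla^dP$ for some $P\in\Poly_{\le d}(A^n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{poly}(v) to the action of the diagonal matrices. This expresses $t(\omega)$ as a fixed integer combination of the values $t(\omega')$, where $\omega'$ is obtained from $\omega$ by keeping a set of at most $d$ rows. So for (i) it suffices to consider frames supported on $d$ given rows. As $\ell\ge d(d+2)$, any $d+2$ such frames have the form $\alpha_0\omega,\dots,\alpha_{d+1}\omega$ for a single $\omega$. The corresponding $(d+1)$-fold difference of $t$ is a $(d+1)$-fold difference of $\alpha\mapsto\alpha t(\omega)$, and hence vanishes. This proves (i).

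For $I\subset[n]$, let $\omega^I$ be obtained from $\omega$ by keeping the columns in $I$. By (i) and Lemma \ref{poly}(v),
\[
t=\sum_{|I|\le d}t_I,\qquad t_I(\omega)=\sum_{I'\subset I}(-1)^{|I\setminus I'|}t(\omega^{I'}).
\]
Each $t_I$ is equivariant and depends only on $\omega^I$. Let $\omega_I$ be the frame whose first rows are the standard basis vectors indexed by $I$. Let $\alpha_I(\omega)\in\cE$ be the matrix whose first columns are the columns of $\omega$ indexed by $I$. In both cases the other entries are zero. Then $\omega^I=\alpha_I(\omega)\omega_I$, so
\begin{equation}\label{normal}
t(\omega)=\sum_{|I|\le d}\alpha_I(\omega)u_I,
\end{equation}
where $u_I=t_I(\omega_I)$ lies in the group generated by $t(\Omega)$. Conversely, \eqref{normal} defines an equivariant map for any choice of the $u_I$, because $\alpha_I(\alpha\omega)=\alpha\alpha_I(\omega)$.

Note that $O(1)$ elements generate a submodule of size $O(1)$. For (ii), expand the $u_I$ in the generators and collect the terms belonging to each generator. For (iii), there are only $O(1)$ distinct $u_I$; choose a lift of each. For (iv), we have $\alpha_I(\omega)u=\omega^*\pi_I^*u$, where $\pi_I\colon A^n\to A^\ell$ moves the coordinates in $I$ to the first places and puts zero elsewhere. So $t(\omega)=\omega^*\sum_I\pi_I^*u_I$.
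\end{proof}

\begin{theorem}[Decomposition theorem]\label{dec}
Assume Theorem \ref{rank} in all degrees at most $d$. Let $U$ be a module of degree $d$ having $r$ generators as a group, and let $t\colon\Omega\to U$ be equivariant. Then there are $N\le r^{O(1)}$ and equivariant maps $\tau_K\colon\Omega\to U$, indexed by the sets $K\subset[N]$ of size at most some constant and each taking $O(1)$ values, such that the maps $t_J=\sum_{K\subset J}\tau_K$ satisfy
\[
t_{[N]}=t\qquad\text{and}\qquad t_J(\Omega)\subset t(\Omega)\quad\text{for all }J\subset[N].
\]
\end{theorem}

\begin{proof}
We induct on $d$. When $d=0$ the map $t$ is constant, and we take $N=0$. Let $d\ge1$.

Put $\theta=C_0r$ with $C_0$ a large constant. Let $W\le\hat U$ be generated by the characters $\lambda$ with $\bias(\nabla^d(\lambda t))\ge e^{-\theta}$. Pulling back by a homomorphism does not decrease the bias (Lemma \ref{twist}(i)), so $W$ is $\cE$-invariant. Thus $U_0=W^\perp$ is a submodule. Write $\bar t=t\bmod U_0$. We first claim that
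\begin{equation}\label{full}
t(\Omega)+U_0=t(\Omega).
\end{equation}
Let $u\in t(\Omega)+U_0$. By Lemma \ref{poly}(iv), the nonempty set $F=\{\bar t=u\bmod U_0\}$ has density at least $e^{-O(r)}$, uniformly in $\theta$. For $\lambda\notin W$ we have $|\E\, e(\lambda t)|\le\|e(\lambda t)\|_{U^d}\le e^{-\theta/2^d}$. Therefore
\[
|U|\,\Prob(t=u)=\sum_{\lambda\in\hat U}\E\, e(\lambda(t-u))\ge|W|\,\Prob(F)-|U|e^{-\theta/2^d}.
\]
As $|U|\le Q^r$, this is positive for $C_0$ large, which gives \eqref{full}.

Next we express $\bar t$ through maps of lower degree. Among the characters used to generate $W$, choose $O(r)$ characters $\lambda_i$ that still generate it. They embed $U/U_0$ in a power of $\T$. Apply Theorem \ref{rank} on the group $\Omega$ to each $\lambda_it$. Let $y_1,\dots,y_{r'}$ be all the resulting polynomials of degree at most $d-1$, normalized to vanish at $0$; here $r'\le r^{O(1)}$. They take values in $q^{-d}\Z/\Z$, by Lemma \ref{poly}(iii). Let $U'$ be the group of $r'$-tuples of maps $\cE\to q^{-d}\Z/\Z$ of degree at most $d-1$, with the action $(\beta u)(\alpha)=u(\alpha\beta)$. This is a module of degree $d-1$ with $O(r')$ generators, and
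\[
y\colon\Omega\to U',\qquad y(\omega)=\big(\alpha\mapsto y_j(\alpha\omega)\big)_{j\le r'}
\]
is equivariant. Each $\lambda_it$ is a sum of functions of $O(1)$ coordinates of $y$, with values in a fixed finite $p$-group. By Lemma \ref{poly}(ii) we conclude that $\bar t=\Psi(y)$ for a map $\Psi$ of degree $O(1)$ from $U'$ to a group containing $U/U_0$.

The induction hypothesis applied to $y$ gives maps $y_J$ for $J\subset[N']$. Put $\bar t_J=\Psi(y_J)$. For each $\omega$ there is $\omega'$ with $y_J(\omega)=y(\omega')$, and then $y_J(\alpha\omega)=y(\alpha\omega')$ for all $\alpha$. Hence $\bar t_J(\alpha\omega)=\alpha\bar t(\omega')$. This shows that $\bar t_J$ is equivariant and takes values in $\bar t(\Omega)$.

The map $1_J\mapsto y_J$ is the restriction of a map of degree $O(1)$ on $\Z^{N'}$, and so the same is true of $1_J\mapsto\bar t_J$. By Lemma \ref{poly}(v), $\bar t_J=\sum_{K\subset J}\bar\tau_K$, where
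\[
\bar\tau_K=\sum_{J\subset K}(-1)^{|K\setminus J|}\bar t_J
\]
vanishes unless $|K|=O(1)$. Each $\bar\tau_K$ is equivariant and takes $O(1)$ values. Lift the nonzero ones to maps $\tau_K$ by Lemma \ref{equiv}(iii).

The remainder $t-\sum_K\tau_K$ is an equivariant map into $U_0$. By Lemma \ref{equiv}(ii) it is a sum of at most $r$ equivariant maps into $U_0$, each taking $O(1)$ values. We give each of these a new index $i>N'$ and call it $\tau_{\{i\}}$. Then $t_{[N]}=t$, and $t_J\equiv\bar t_{J\cap[N']}\pmod{U_0}$ for every $J$. By \eqref{full}, $t_J$ takes values in $t(\Omega)$.
\end{proof}

\begin{corollary}\label{cubature}
In the situation of Theorem \ref{dec}, there are $r^{O(1)}$ equivariant maps $t_i\colon\Omega\to t(\Omega)$, each taking $O(1)$ values, and integers $n_i$, such that $\Phi(t)=\sum_in_i\Phi(t_i)$ for every map $\Phi$ of degree at most $2$ on $U$.
\end{corollary}

\begin{proof}
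The map $1_J\mapsto\Phi(t_J)$ extends to a map of degree $O(1)$ on $\Z^N$. Apply Lemma \ref{poly}(v), and use the maps $t_J$ with $|J|=O(1)$.
\end{proof}

We will use the following remark twice. Suppose that $\omega\mapsto\omega^*\mathbf a$ takes $O(1)$ values, and that $\ell$ is large enough for a multilinear map on $A^n$ to be determined by its pullbacks. Then the entries of $\mathbf a$ of any given order generate a group of size $O(1)$. Indeed, each value imposes $O(1)$ conditions on the coefficients of a linear relation among these entries, so the relations form a subgroup of index $O(1)$.

\section{From bias to rank}\label{sec-rank}

We now prove Theorem \ref{rank} by induction on $d$. When $d=1$ the polynomial $P$ is constant. Let $d\ge2$, and assume the theorem in lower degrees. Note that $\|e(P)\|_{U^d}^{2^d}=\bias(\nabla^dP)$. By Lemma \ref{poly}(iii) this quantity factors over the Sylow subgroups of $G$, so we may assume that $G$ is $q$-torsion with $q=p^a$.

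We begin with the case of bounded $r$. The sampling and local correction below follow Bogdanov--Viola \cite{bv} and \cite{gt-poly,kl}.

\begin{proposition}[The bounded case]\label{bounded}
If $P\in\Poly_{\le d}(G)$ and $\bias(\nabla^dP)\ge c>0$, then $P$ is a function of $O_c(1)$ elements of $\Poly_{\le d-1}(G)$.
\end{proposition}

\begin{proof}
Consider a sequence of pairs $(G,P)$ satisfying the hypothesis. It suffices to obtain a uniform bound along some subsequence. Asymptotic notation refers to this sequence, and we pass to subsequences freely.

We first claim the following. If $R$ has degree at most $j<d$ on $G\times G'$, where $G'$ is $q$-torsion, then $g_R(x)=\E_{h\in G'}e(R(x,h))$ is within $o(1)$ in $L^2$ of a function of $O(1)$ elements of $\Poly_{\le j}(G)$. This is clear if $j=0$ or $\|g_R\|_2=o(1)$. Otherwise we may assume that $\E\, e(R(x,h)-R(x,h'))=\|g_R\|_2^2\gg1$. The $j$-th derivative of $R(x,h)-R(x,h')$ then has bias $\gg1$, and by Lemma \ref{twist}(i) this persists on the subgroup $h'=0$. Theorem \ref{rank} in degree $j$ shows that $R(x,h)-R(x,0)$ is a function of $O(1)$ polynomials of degree at most $j-1$. By Fourier expansion, $g_R$ equals $e(R(x,0))$ times a bounded linear combination of $O(1)$ functions $g_{R'}$ with $R'$ of degree at most $j-1$. The claim follows by induction on $j$.

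By Theorem \ref{q-jst}, after subtracting a polynomial of lower degree we may assume that $\beta=\E\, e(P)$ satisfies $|\beta|\gg1$. We may also assume $P(0)=0$, so that $P$ takes values in $q^{-d}\Z/\Z$. For every $x$,
\begin{equation}\label{dual}
\overline\beta\, e(P(x))=\E_he(-\partial_hP(x)).
\end{equation}
Replace this average by one over $O(1)$ random values of $h$ and apply Chebyshev's inequality. We find a function $P'$ of $O(1)$ derivatives of $P$, with values in $q^{-d}\Z/\Z$, which equals $P$ outside a set of density $2^{-d-3}$. For $h\in G^{d+1}$ put
\[
\Psi(x,h)=\sum_{0\ne\epsilon\in\{0,1\}^{d+1}}(-1)^{|\epsilon|+1}P'(x+\epsilon\cdot h).
\]
Since $P$ has degree at most $d$, for every $x$ we have $\Psi(x,h)=P(x)$ for at least three quarters of all $h$. On the other hand, $\Psi$ is a function of $O(1)$ polynomials of degree at most $d-1$. So for each $v$, the function $x\mapsto\Prob_h(\Psi(x,h)=v)$ is a bounded combination of $O(1)$ functions $g_R$.

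By the claim, $P$ agrees outside a set of density $o(1)$ with a function of a tuple $y$ of $O(1)$ elements of $\Poly_{\le d-1}(G)$. The exceptional set is a union of fibres of $(P,y)$. Nonempty fibres have density $\gg1$ by Lemma \ref{poly}(iv), so the exceptional set is eventually empty.
\end{proof}

Now let $r$ be arbitrary. The group $G$ is a direct summand of $A^n$ for some $n$, where $A=\bigoplus_{b=1}^a\Z/p^b\Z$, so we may assume that $G=A^n$. Put $\tilde A=(\Z/q\Z)^a$. We regard multilinear maps on $A^n$ as forms mod $q$ on $\tilde A^n$. By Lemma \ref{forms}(ii),
\[
\nabla^dP=\sum_{j\le r^{O(1)}}a_j\,b_j,
\]
where each term is a product of two forms on $\tilde A^n$ of order at most $d-1$.

Take $\ell=\max(ad,d(d+2))$, and let $t(\omega)=(\omega^*a_j,\omega^*b_j)_j$. This is an equivariant map into a module of degree $d-1$. Let $\Phi$ be the quadratic map $(a_j',b_j')_j\mapsto\sum_ja_j'b_j'$ on this module. Then
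\[
\Phi(t(\omega))=\omega^*\nabla^dP\in\nabla^d\Poly_{\le d}(A^\ell)\qquad\text{for all }\omega.
\]
Corollary \ref{cubature} is available in degree $d-1$, and gives maps $t_i$ and integers $n_i$. Since $t_i(\Omega)\subset t(\Omega)$, the equivariant map $\Phi(t_i)$ also takes values in $\nabla^d\Poly_{\le d}(A^\ell)$. By Lemma \ref{equiv}(iv), there are $P_i\in\Poly_{\le d}(G)$ and forms $a_{ij},b_{ij}$ on $\tilde A^n$ with
\[
\Phi(t_i(\omega))=\omega^*\nabla^dP_i,\qquad t_i(\omega)=(\omega^*a_{ij},\omega^*b_{ij})_j.
\]
As $\ell\ge ad$, it follows that $\nabla^dP_i=\sum_ja_{ij}b_{ij}$ and $\nabla^dP=\sum_in_i\nabla^dP_i$.

For fixed $i$, the $a_{ij}$ range over a set of size $O(1)$, by the remark after Corollary \ref{cubature}. Collecting terms, $\nabla^dP_i$ has rank $O(1)$, and so it has bias $\gg1$ by Lemma \ref{forms}(i). By Proposition \ref{bounded}, $n_iP_i$ is a function of $O(1)$ polynomials of degree at most $d-1$. Finally, $P-\sum_in_iP_i$ has degree at most $d-1$. This proves Theorem \ref{rank}. In particular, Theorem \ref{dec} holds in every degree.

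\section{Descending from an extension}\label{sec-descent}

In this section we deduce Theorem \ref{descent}. We induct on $k$, the case $k=0$ being trivial. Let $g(x)$ be the average of $e(P)$ over $\pi^{-1}(x)$. Then $|\langle f,g\rangle|\ge e^{-r}$, so $\|g\|_2\ge e^{-r}$. For any function $\phi$ on $G$,
\begin{equation}\label{anti}
|\langle g,\phi\rangle|=|\langle e(P),\phi\circ\pi\rangle|\le\|\phi\|_{U^{k+1}(G)}.
\end{equation}
Choose a section $s$ of $\pi$ separately in each primary component of each coordinate. It has degree $O(1)$ by Lemma \ref{poly}(ii). Since $g=\E_{z\in\ker\pi}e(P(s(\cdot)+z))$, there is a polynomial $Q$ on $G$ of degree at most $D=O(1)$ with $|\langle g,e(Q)\rangle|\ge e^{-2r}$.

If $D>k$, then \eqref{anti} and the monotonicity of the Gowers norms give $\|e(Q)\|_{U^D}\ge e^{-2r}$. By Theorem \ref{rank} and Fourier expansion, $e(Q)$ is a linear combination of phases of degree at most $D-1$, whose coefficients have $\ell^1$ norm at most $\exp(r^{O(1)})$. One of these phases has correlation at least $\exp(-r^{O(1)})$ with $g$. After $O(1)$ such steps we obtain $Q\in\Poly_{\le k}(G)$ such that
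\[
\beta=\E\, e(P-Q\circ\pi)\quad\text{satisfies}\quad|\beta|\ge\exp(-r^{O(1)}).
\]
Apply the identity \eqref{dual} to $P-Q\circ\pi$. It shows that $(fe(-Q))\circ\pi$ has correlation at least $|\beta|e^{-r}$ with $e(-\partial_h(P-Q\circ\pi))$ for some $h$. This phase has degree at most $k-1$, so the induction hypothesis applied to $fe(-Q)$ completes the proof.

\section{Symmetrizing forms over a prime field}\label{sec-tame}

In this section all forms are $\F_p$-valued multilinear forms on an $\F_p$-vector space, and $k\ge2$. We write $R_g=gT-T$ for $g\in\fS_k$. If $k=2d$, let $\sigma$ be the permutation exchanging $i$ and $d+i$ for all $i\le d$. For $d$-forms $a,b$, write $a\otimes b=a(x_1,\dots,x_d)b(x_{d+1},\dots,x_{2d})$.

\begin{definition}[Tame forms]
A $k$-form $T$ is \emph{$s$-tame} if every $R_g$ has rank at most $s$ and, in the case $p=2$ and $k=2d$, we also have
\begin{equation}\label{tame-eq}
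R_\sigma=\sum_{i\le s}(a_i\otimes b_i-b_i\otimes a_i)+R',
\end{equation}
where $R'$ is a sum of at most $s$ products along bipartitions other than $\{[d],[2d]\setminus[d]\}$.
\end{definition}

\begin{theorem}[Tame forms are nearly symmetric]\label{tame}
An $r$-tame $k$-form on $\F_p^n$ is the sum of a symmetric form and a form of rank $r^{O(1)}$.
\end{theorem}

We deduce this from a statement without bounds.

\begin{proposition}\label{abstract}
Let $V$ be an $\F_p$-vector space of any dimension. A $k$-form on $V$ which is $s$-tame for some finite $s$ is the sum of a symmetric form and a form of finite rank.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{tame} from Proposition \ref{abstract}]
We first show that for each fixed $s$, the $s$-tame forms on the spaces $\F_p^n$ are within rank $O_s(1)$ of symmetric forms. If not, take a sequence $T_j$ of such forms whose distance from the symmetric forms tends to infinity. By Theorem \ref{q-bdr} we may pass to a subsequence in which each $T_j$ is a pullback of all the later ones. A nonprincipal ultraproduct $T_\infty$ of the $T_j$ is $s$-tame, and each $T_j$ is a pullback of $T_\infty$. Proposition \ref{abstract} applied to $T_\infty$ bounds all the distances, a contradiction.

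Now let $T$ be $r$-tame. Let $\mathbf a$ be the tuple consisting of $T$ and all the factors in the identities that witness this. Apply Corollary \ref{cubature} to $t(\omega)=\omega^*\mathbf a$, with $q=p$, $A=\F_p$ and $\ell=k(k+2)$. By Lemma \ref{equiv}(iv), $t_i(\omega)=\omega^*\mathbf a_i$ for tuples $\mathbf a_i$ on $\F_p^n$. Their first entries $T_i$ satisfy $T=\sum_in_iT_i$.

Each identity satisfied by $\mathbf a$ can be tested on frames, and $t_i(\Omega)\subset t(\Omega)$. So $\mathbf a_i$ satisfies the same identities. Its entries of each order span a space of dimension $O(1)$. Expanding in a basis and collecting terms, we see that $T_i$ is $O(1)$-tame. Thus each of the $r^{O(1)}$ forms $T_i$ is within rank $O(1)$ of a symmetric form.
\end{proof}

\subsection{Primitive functionals}

It remains to prove Proposition \ref{abstract}. The description \eqref{graded} below is a multilinear analogue of the freeness theorem of Erman, Sam and Snowden \cite{ess}. The squares that appear for $p=2$ play the same role as in Levine's quasi-Lie algebras \cite{levine}.

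For a finite nonempty set $I$, let $\cA_I$ be the space of multilinear maps $V^I\to\F_p$. Let $\cA_I^j$ be the span of the products of $j$ forms over partitions of $I$ into $j$ nonempty blocks. Put $\cP_I=\cA_I/\cA_I^2$, and let $\cH_I\le\cP_I$ be the subspace fixed by all permutations of $I$. Spaces $\cH_I$ with the same $|I|$ are canonically identified. A \emph{primitive} on $I$ is a linear functional on $\cA_I$ that vanishes on $\cA_I^2$.

Let $I,J$ be disjoint, let $z,w$ be functionals on $\cA_I,\cA_J$, and let $X\in\cA_{I\cup J}$. The \emph{contraction} of $X$ by $w$ is the form $x_I\mapsto w(X(x_I,\cdot))$. We define $(zw)(X)$ by applying $z$ to this contraction. This product (the Arens product) is associative and compatible with relabelling the slots, but it is not commutative.

Let $z_1,\dots,z_j$ be primitives on the blocks of a partition $\pi$ of $I$. Apply them one at a time to a product of forms over a partition $\pi'$. The result is zero unless $\pi$ refines $\pi'$. If $\pi=\pi'$, it is the product of the values of the $z_i$ on the corresponding factors. Hence $z_1\cdots z_j$ vanishes on $\cA_I^{j+1}$, and its restriction to $\cA_I^j$ does not depend on the order of the factors. Testing against these functionals shows that multiplication gives an isomorphism
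\begin{equation}\label{graded}
\bigoplus_{|\pi|=j}\ \bigotimes_{B\in\pi}\cP_B\cong\cA_I^j/\cA_I^{j+1}.
\end{equation}
It also follows that a commutator of primitives is primitive.

Let $z$ be a primitive, and let $z'$ be its copy on a disjoint set under a bijection. We call the primitive $zz'-z'z$ a \emph{square}. If $\kappa$ is the involution exchanging the two sets by this bijection, then inside any product of primitives
\begin{equation}\label{square}
(\cdots(zz'-z'z)\cdots)(T)=-(\cdots zz'\cdots)(R_\kappa).
\end{equation}
We write $\cZ$ for the span of the squares on any given set of slots.

\subsection{Raising the filtration}

Write $\cA^j=\cA^j_{[k]}$. Suppose that $R_g\in\cA^j$ for all $g$, where $j\ge2$; this holds initially for $j=2$. We will subtract a form of finite rank from $T$ so as to obtain the same property for $j+1$. As $\cA^{k+1}=0$, this will prove the proposition. Let $\bar R_g$ be the image of $R_g$ in $\cA^j/\cA^{j+1}$. The relevant condition is
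\begin{equation}\label{nosquare}
(z_1\cdots z_{j-1})(T)=0\quad\text{for all primitives $z_i$ with }z_1\in\cZ.
\end{equation}

\begin{lemma}\label{cob}
If $p$ is odd or \eqref{nosquare} holds, then the cocycle $g\mapsto\bar R_g$ is a coboundary.
\end{lemma}

\begin{proof}
By \eqref{graded} and Shapiro's lemma, it suffices to fix a partition $\pi=\{B_1,\dots,B_j\}$ and to consider the $\pi$-component $c_g\in\bigotimes_i\cP_{B_i}$ of $\bar R_g$, for $g$ in the stabilizer of $\pi$.

If $g$ permutes only $B_1$, then $(z_1\otimes\dots\otimes z_j)(c_g)=z_1(gT'-T')$, where $T'$ is the contraction of $T$ by $z_2\cdots z_j$. Let $z_2,\dots,z_j$ range over dual bases for the finitely many factors occurring in $c$. We see that the restriction of $c$ to $\fS_{B_1}$ is a coboundary. The same holds for every block. By the K\"unneth formula in degree one, the restriction of $c$ to $\prod_i\fS_{B_i}$ is a coboundary.

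After subtracting a coboundary, we may therefore assume that $c$ vanishes on this normal subgroup. It is then a cocycle, with values in $\bigotimes_i\cH_{B_i}$, for the group that permutes the blocks of equal size. Choose a basis of $\cH_B$ for each size of $B$. The group permutes the product basis. The stabilizer of a basis element is generated by transpositions of two blocks carrying the same basis vector. By Shapiro's lemma again, it suffices to show that the coefficient of this basis element in $c$ vanishes on the stabilizer.

This coefficient is a homomorphism to $\F_p$, so we are done if $p$ is odd. Let $p=2$, and let the involution $\kappa$ exchange two such blocks. Extend the relevant coordinate functionals to primitives, using copies $z,z'$ on the two exchanged blocks. The coefficient is then $(z\otimes z'\otimes z_3\otimes\dots\otimes z_j)(c_\kappa)$. This functional is $\kappa$-invariant, so the coboundary that we subtracted does not affect its value. The value is thus $(zz'z_3\cdots z_j)(R_\kappa)$, which vanishes by \eqref{square} and \eqref{nosquare}.
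\end{proof}

When Lemma \ref{cob} applies, we finish the step by subtracting an element of $\cA^j$. It remains to arrange \eqref{nosquare} when $p=2$.

Let $j=2$. Squares on $[k]$ exist only if $k=2d$. The value of a primitive on $T$ is unchanged by relabelling, so we may take $\kappa=\sigma$ in \eqref{square}. Then \eqref{nosquare} follows from \eqref{tame-eq}.

Let $j\ge3$, and write $b(z_1,\dots,z_{j-1})=(z_1\cdots z_{j-1})(T)$. Since $R_g\in\cA^j$, this is unchanged by relabelling the slots. In particular, the contraction of $T$ by $z_2\cdots z_{j-1}$ defines an element of $\cH$. Suppose that one argument of $b$ lies in $\cZ$. By \eqref{square}, $b$ is then independent of the order of its arguments. Moreover, as a function of any other argument, $b$ is evaluation at an element of $\cH$ lying in the span of the finitely many factors of the $\bar R_g$. Consequently only finitely many functionals $b(\cdot,z_2,\dots,z_{j-1})$ occur on $\cZ$. Each of them is evaluation at a contraction of $T$.

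So there are finite-dimensional subspaces $\cH'\le\cH$, one for each order, with the following property. On the set where $z_1\in\cZ$, the function $b$ is, in each argument, evaluation at an element of $\cH'$. Choose bases $h_\nu$ of these subspaces and dual primitives $w_\nu$. We can do this so that for each $\nu$ either $w_\nu\in\cZ$, or $\cZ$ annihilates $h_\nu$. Put
\[
\bar E=\sum_{|\pi|=j-1}\ \sum_{(\nu_B)_{B\in\pi}}b\big((w_{\nu_B})_{B\in\pi}\big)\bigotimes_{B\in\pi}h_{\nu_B},
\]
where the inner sum is over the labellings with at least one $w_{\nu_B}$ in $\cZ$. This is an $\fS_k$-invariant element of $\cA^{j-1}/\cA^j$. Lift it to $E\in\cA^{j-1}$, which has finite rank because $j\ge3$. Then $gE-E\in\cA^j$ for all $g$. Expanding each argument in the $w_\nu$ shows that
\[
(z_1\cdots z_{j-1})(E)=b(z_1,\dots,z_{j-1})\quad\text{whenever }z_1\in\cZ.
\]
Hence $T-E$ satisfies \eqref{nosquare}. This completes the proof of Proposition \ref{abstract}.

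\section{Finding a correlating form}\label{sec-A}

In this section we transfer Theorem \ref{q-mil} from vector spaces to $X=(\Z/q\Z)^n$, and use it to find multilinear forms. Here $q$ is any positive integer. A \emph{row} of $X^j$ is a set obtained by fixing all coordinates but one.

\begin{lemma}\label{affine}
Let $B$ be a finite $q$-torsion group, let $A\subset X$, and let $\xi\colon A\to B$ respect at least $e^{-r}|X|^3$ additive quadruples in $A$. Then $\xi$ agrees with an affine map $X\to B$ at $e^{-O(r)}|X|$ points.
\end{lemma}

\begin{proof}
By the Balog--Szemer\'edi--Gowers theorem \cite{tv} and Theorem \ref{q-pfr}, at least $e^{-O(r)}|X|$ points of the graph of $\xi$ lie in one coset of a subgroup $\Sigma\le X\times B$ with $|\Sigma|\le|X|$. The projection of $\Sigma$ to $X$ has index $e^{O(r)}$. By the Smith normal form, it contains all but $O(r)$ vectors of some basis of $X$. Lifting these vectors to $\Sigma$, we find a subgroup $\Sigma'\le\Sigma$ of index $e^{O(r)}$ which is the graph of a homomorphism on a direct summand of $X$. Some coset of $\Sigma'$ contains $e^{-O(r)}|X|$ points of the graph of $\xi$, and this coset is contained in the graph of an affine map on $X$.
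\end{proof}

\begin{lemma}\label{multi}
Let $B$ be a finite $q$-torsion group and let $A\subset X^j$ have density at least $e^{-r}$. If $\xi\colon A\to B$ agrees on each row with an affine map, then it agrees with a multiaffine map $X^j\to B$ on a set of density $\exp(-r^{O(1)})$.
\end{lemma}

\begin{proof}
Suppose first that $pB=0$ for a prime $p\mid q$. Then $\xi$ takes the same value at two points of $A$ in one row that differ by an element of $pX$. If $A$ has relative density $\alpha$ in a coset of $(pX)^j$, then it contains a proportion at least $\alpha^{2^j}$ of the $j$-dimensional boxes in that coset. As $\xi$ is constant on each such box, it takes a single value on a set of relative density at least $\alpha^{2^j}$.

Keep only the cosets with $\alpha\ge e^{-r}/2$, and only one such set in each of them. Call the resulting set $A'$. On $A'$, the map $\xi$ descends to a map $\bar\xi$ on a subset of $(X/pX)^j$. Choose $j$ sections $X/pX\to X$ independently and uniformly at random. For some choice, the points that are mapped into $A'$ have density $e^{-O(r)}$. On these points $\bar\xi$ is a Freiman multihomomorphism. By Theorem \ref{q-mil}, it agrees with a multiaffine map on a set of density $\exp(-r^{O(1)})$. Since $A'$ has relative density $e^{-O(r)}$ in each of the corresponding cosets, the lemma follows in this case.

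In general we induct on the exponent of $B$. Take a prime $p$ dividing it, and apply the first case to $\xi\bmod pB$. The resulting multiaffine map lifts to $B$, because $X$ is free over $\Z/q\Z$. After subtracting the lift, $\xi$ takes values in $pB$ on a set of density $\exp(-r^{O(1)})$. It is still a Freiman homomorphism on each row. Applying Lemma \ref{affine} in each direction in turn, we pass to a subset of density $\exp(-r^{O(1)})$ on whose rows it agrees with affine maps into $pB$. Now apply the induction hypothesis.
\end{proof}

The next proposition is based on Gowers's argument for producing additive quadruples \cite{gowers}. The extra twist $\Phi$ is needed in Section \ref{sec-two}.

\begin{proposition}[Correlating forms]\label{stepA}
Let $Y=(\Z/q\Z)^{n'}$ and $j\ge1$. For each $y\in Y$, let $F_y\colon X\to\C$ be $1$-bounded and let $\Phi_y$ be a $j$-form mod $q$ on $X$. For $h\in X^j$ and $\xi\in\hat Y$, put
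\[
w(h,\xi)=\E_x\big|\E_y\,\Delta_{h_1}\cdots\Delta_{h_j}F_y(x)\,e(-\Phi_y(h)-\xi(y))\big|^2.
\]
If $\E_h\max_\xi w(h,\xi)\ge e^{-r}$, then there is a multilinear $L\colon Y\times X^j\to\Z/q\Z$ with
\[
\E_{y,y'}\,\Lambda\big(F_y\overline{F_{y'}},\ \Phi_y-\Phi_{y'}+L(y-y',\cdot)\big)\ge\exp(-r^{O(1)}).
\]
\end{proposition}

\begin{proof}
Choose $\xi(h)$ with $w(h,\xi(h))\ge e^{-r}/2$ for all $h$ in a set $A$ of density at least $e^{-r}/2$. Consider a subset $A_1$ of $A$ having relative density $\alpha$ in some row, say in the first direction. With $h_2,\dots,h_j$ fixed, put
\[
v_{y,y'}(x)=\Delta_{h_2}\cdots\Delta_{h_j}(F_y\overline{F_{y'}})(x)\,e\big(-(\Phi_y-\Phi_{y'})(x,h_2,\dots,h_j)\big)
\]
and $b_z(h_1)=1_{A_1}(h)e(-\xi(h)(z))$. Expanding the square in $w$ gives
\[
\alpha e^{-r}/2\le\E_{y,y'}\E_{x,h_1}b_{y-y'}(h_1)\,v_{y,y'}(x+h_1)\overline{v_{y,y'}(x)}\le\E_z\|b_z\|_{U^2(X)}.
\]
The quantity $|X|^3\E_z\|b_z\|_{U^2}^4$ counts the additive quadruples in $A_1$ respected by $\xi$. So there are at least $(\alpha e^{-r}/2)^4|X|^3$ of them.

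Apply Lemma \ref{affine} on the dense rows, in each direction in turn, and then Lemma \ref{multi}. As $w\ge0$, we get a multiaffine $\Xi$ with $\E_hw(h,\Xi(h))\ge\exp(-r^{O(1)})$. Let $L(y,h)$ be the part of $\Xi(h)(y)$ that is linear in every $h_i$. Each of the other parts is independent of some $h_i$. Expanding the square again and applying Lemma \ref{twist}(ii) for each $y,y'$ gives the claim.
\end{proof}

\section{The obstruction in characteristic two}\label{sec-two}

In this section we prove Theorem \ref{sym}. The main task is to show that a form mod $2$ with $\Lambda(f,T)$ large is tame. We show that a form which is not tame restricts to an explicit model, and that the model cannot correlate with any function.

\subsection{The model forms}

Write the coordinates of $x\in\Z^{dM}$ as $x(\alpha,i)$, with \emph{colour} $\alpha\in[d]$ and $i\in[M]$. For an ordered $d$-tuple $I$ of distinct slots in $[2d]$, put
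\[
\mu_i(x_I)=\prod_{\alpha=1}^dx_{I_\alpha}(\alpha,i),\qquad\rho(x_I)=\sum_{i=1}^M\mu_i(x_I).
\]
Define a $2d$-form mod $2$ by
\[
\phi_{d,M}=\sum_{(I,J)}\ \sum_{i<j}\mu_i(x_I)\mu_j(x_J),
\]
where $(I,J)$ ranges over the pairs of disjoint $d$-tuples with $I_d<J_d$. For $d=2$ this is a variant of the example in \cite{mil-sym}. When $d\ge2$, we claim that
\begin{equation}\label{phi-defect}
g\phi_{d,M}-\phi_{d,M}=\sum_{(I,J):\ g^{-1}I_d>g^{-1}J_d}\rho(x_I)\rho(x_J).
\end{equation}
Indeed, the left side equals the right side with the diagonal terms $\mu_i(x_I)\mu_i(x_J)$ omitted. These terms cancel in pairs, under the exchange of $I_1$ and $J_1$.

\begin{proposition}[The model does not correlate]\label{model}
Let $d\ge2$, let $q$ be even, and assume Theorem \ref{sym} for all orders less than $2d$. If $\Lambda(f,\phi_{d,M})\ge e^{-r}$ for some $1$-bounded $f$ on $(\Z/q\Z)^{dM}$, then $M\le r^{O(1)}$.
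\end{proposition}

\begin{proof}
We induct on $d$. Write the group as $Y\times X$, where $Y$ consists of the coordinates of colour $1$. For $y\in Y$, let $\Phi_y$ be the form $\phi_{d-1,M}$ on $X$, with the terms indexed by $i<j$ multiplied by $y_iy_j$. It is the pullback of $\phi_{d-1,M}$ under multiplication of one colour by $y$. For $a,a'\in Y$, $b\in X$ and $h\in X^{2d-2}$ we have
\[
\phi_{d,M}\big((a,0),(a',b),h\big)=\partial_a\partial_{a'}\Phi_y(h),
\]
where the derivatives are taken in $y$.

Put $F_y=f(y,\cdot)$ and $g_h(y,x)=\Delta_{h_1}\cdots\Delta_{h_{2d-2}}F_y(x)e(-\Phi_y(h))$. Using Lemma \ref{twist}(i), restrict the first slot to $Y$ and the last $2d-2$ slots to $X$. In the notation of Proposition \ref{stepA}, Parseval's identity gives
\[
e^{-r}\le\E_h\E_a\big|\E_{y,x}\Delta_{(a,0)}g_h(y,x)\big|^2=\E_h\sum_\xi w(h,\xi)^2\le\E_h\max_\xi w(h,\xi).
\]
By that proposition there is a multilinear $L$ such that, for a set of \emph{good} pairs $(y,y')$ of density $\exp(-r^{O(1)})$, the form
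\[
T_{y,y'}=\Phi_y-\Phi_{y'}+L(y-y',\cdot)
\]
satisfies $\Lambda(F_y\overline{F_{y'}},T_{y,y'})\ge\exp(-r^{O(1)})$.

Suppose that $d=2$, and view all forms as $\T$-valued. Then
\[
\Phi_y(h,h')-\Phi_y(h',h)=\tfrac12(y\cdot h)(y\cdot h')+\tfrac12\sum_iy_ih_ih_i'.
\]
Consider the trilinear form
\[
B(z,h,h')=L(z,h,h')-L(z,h',h)+\tfrac12\sum_iz_ih_ih_i'.
\]
By Lemmas \ref{twist}(iv) and \ref{forms}, $B(y-y',\cdot)$ has bias at least $\exp(-r^{O(1)})$ for each good pair. The bias of $B$ is the average of the biases of its slices, so $B$ has rank $r^{O(1)}$. Every product of order three has a linear factor. Hence $B$ vanishes on $Y_0\times X_0\times X_0$ for subgroups $Y_0,X_0$ of index $\exp(r^{O(1)})$. Taking $h=h'$ shows that $z\cdot h$ is even on $Y_0\times X_0$. This forces $[Y:Y_0][X:X_0]\ge2^M$, so $M\le r^{O(1)}$.

Now let $d\ge3$. By Theorem \ref{sym}(ii) in order $2d-2$, each good $T_{y,y'}$ is within rank $r^{O(1)}$ of a symmetric form. By \eqref{phi-defect}, $g\Phi_y-\Phi_y$ has rank $O(1)$ for $g\in\fS_{2d-2}$. Averaging biases of slices as before, $gL-L$ has rank $r^{O(1)}$ for every permutation $g$ of the slots in $X$. So the $(2d-1)$-form
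\[
\big((y_i,x_i)\big)_{i\le2d-1}\mapsto\sum_iL\big(y_i,(x_j)_{j\ne i}\big)
\]
on $Y\times X$ satisfies the hypothesis of Theorem \ref{sym}(i), with $r^{O(1)}$ in place of $r$. Restricting the conclusion to $Y\times X^{2d-2}$, we write $L$ as a form symmetric in the slots in $X$ plus $r^{O(1)}$ products. Let $Y_0$ be the common kernel of those factors that involve only the slot in $Y$. Then $Y_0$ has index at most $\exp(r^{O(1)})$, and for $z\in Y_0$ the form $L(z,\cdot)$ is within rank $r^{O(1)}$ of a symmetric form.

There are $y'$ and a coset of $Y_0$ such that the $y$ in this coset with $(y,y')$ good have density at least $\exp(-r^{O(1)})$ in $Y$. A Hamming ball of radius $M/4$ in $\F_2^M$ has density at most $e^{-M/8}$. So, unless $M\le r^{O(1)}$, two such points $y_1,y_2$ differ mod $2$ in at least $M/4$ coordinates. We may assume that $y_1$ is odd and $y_2$ is even on a set of $M'\ge M/8$ coordinates. The form
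\[
\Phi_{y_1}-\Phi_{y_2}=T_{y_1,y'}-T_{y_2,y'}-L(y_1-y_2,\cdot)
\]
is within rank $r^{O(1)}$ of a symmetric form, and its restriction to these coordinates is $\phi_{d-1,M'}$. By Lemma \ref{forms}(i),(iii), there is a polynomial $P$ on an extension of bounded torsion with $\Lambda(e(P),\phi_{d-1,M'})\ge\exp(-r^{O(1)})$. The induction hypothesis gives $M'\le r^{O(1)}$.
\end{proof}

\subsection{Correlating forms are tame}

\begin{proposition}\label{is-tame}
Let $p\mid q$ be prime, and assume Theorem \ref{sym} for all orders less than $k$. If $T$ is a $k$-form mod $p$ and $\Lambda(f,T)\ge e^{-r}$ for some $1$-bounded $f$ on $(\Z/q\Z)^n$, then $T$ is $r^{O(1)}$-tame.
\end{proposition}

\begin{proof}
By Lemmas \ref{twist}(iv) and \ref{forms}(ii), $R_g$ has rank $r^{O(1)}$ when $g$ is a transposition, and hence for all $g$. So we may assume that $p=2$ and $k=2d$. If $d=1$, then $R_\sigma$ is an alternating bilinear form, and \eqref{tame-eq} follows from its normal form. Let $d\ge2$.

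Fix decompositions of the $R_g$ into $r^{O(1)}$ products. Let $\mathcal Y$ be the set of factors of order less than $d$. Let $U$ be the span of the factors of order $d$ and their permutations. The products in $R_\sigma$ along $\{[d],[2d]\setminus[d]\}$ add up to some $\beta\in U\otimes U$. Let $2\le M\le r^{O(1)}$ and $\theta\le r^{O(1)}$ be chosen later, in that order. Let $W\le U$ be the span of the forms with bias at least $e^{-\theta}$, and let $W^\perp$ be its annihilator in the dual of $U$.

Suppose that $\beta(v,v)=0$ for all $v\in W^\perp$. Then $\beta$ is a sum of terms $a\otimes b-b\otimes a$ and terms with one factor in $W$. Elements of $W$ have rank $r^{O(1)}$, so the latter terms are sums of products along other bipartitions. This gives \eqref{tame-eq}. We therefore assume that $\beta(v,v)=1$ for some $v\in W^\perp$, and seek a contradiction.

We claim that there are vectors $x_{\alpha,i}\in\F_2^n$, for $\alpha\in[d]$ and $i\in[M]$, such that:
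\begin{itemize}
\item the forms in $\mathcal Y$ vanish on all tuples of these vectors;
\item $u(x_{1,i},\dots,x_{d,i})=v(u)$ for all $u\in U$ and $i\in[M]$;
\item the forms in $U$ vanish on all $d$-tuples other than permutations of these.
\end{itemize}
Choose the vectors independently at random. Let $F$ be the event that $\mathcal Y$ vanishes on all tuples and $U$ vanishes on all tuples with a repeated index. It is an intersection of events that each involve fewer than $d$ of the vectors. The remaining requirements prescribe, for each $d$-element set $K$ of indices taken in a fixed order, that $u(x_K)=v_K(u)$ for all $u\in U$, where $v_K\in\{0,v\}$. With $D=\binom{dM}{d}$, the probability of success is
\[
|U|^{-D}\sum_{(u_K)\in U^D}\E\,1_F\,(-1)^{\sum_K(u_K(x_K)+v_K(u_K))}.
\]
The terms with all $u_K\in W$ add up to $|W|^D$ times the probability that $F$ holds and $W$ vanishes on all tuples. This event contains the origin. By Lemma \ref{poly}(iv) its probability is at least $\exp(-(rM)^{O(1)})$, uniformly in $\theta$. If some $u_K\notin W$, fix the vectors outside $K$. Every other factor then omits a vector of $K$, so by Lemma \ref{twist}(ii) the term has size at most $e^{-\theta/2^d}$. A suitable $\theta=(rM)^{O(1)}$ proves the claim.

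Let $\iota\colon\Z^{dM}\to\Z^n$ send the basis vectors to lifts of the $x_{\alpha,i}$. Then each $\iota^*R_g$ lies in the span of the forms $\rho(x_I)\rho(x_J)$. These forms are indexed by unordered pairs $\{I,J\}$. They are linearly independent, as one sees by evaluating on the permutations of the tuple of basis vectors indexed by
\begin{equation}\label{tuple}
\big((1,1),\dots,(d,1),(1,2),\dots,(d,2)\big).
\end{equation}
Their span is therefore the permutation module $\F_2[\fS_{2d}/\langle\sigma\rangle]$. By Shapiro's lemma, the class of a cocycle in this module is determined by the value on \eqref{tuple} of its entry at $\sigma$. This value is $\beta(v,v)=1$ for the cocycle $\iota^*R_g$. It is also $1$ for the cocycle \eqref{phi-defect}. Hence
\[
\iota^*T=\phi_{d,M}+S+E,
\]
with $S$ symmetric and $E$ of rank $O(1)$. By Lemmas \ref{twist}(i) and \ref{forms}(i),(iii), we get $\Lambda(f',\phi_{d,M})\ge e^{-O(r)}$ for some $1$-bounded $f'$ on $(\Z/q'\Z)^{dM}$, where $q'=O(1)$. The constants here do not depend on $M$ or $\theta$. If $M$ is a large enough power of $r$, this contradicts Proposition \ref{model}.
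\end{proof}

\begin{proof}[Proof of Theorem \ref{sym}]
We induct on $k$, and for fixed $k$ on $N$, for all $q$ simultaneously. The case $N=1$ is trivial. Let $p$ be a prime dividing $N$. As a $\T$-valued map, $T\bmod p$ is $(N/p)T$. This form is $r^{O(1)}$-tame: in case (i) this is immediate, and in case (ii) it follows from Lemma \ref{twist}(iii) and Proposition \ref{is-tame}.

By Theorem \ref{tame}, $T\bmod p$ is a symmetric form plus $r^{O(1)}$ products. Lift the symmetric form to a symmetric form $S$ mod $N$, and lift the factors of the products to obtain a form $E$ mod $N$ of rank $r^{O(1)}$. Then $T-S-E$ is annihilated by $N/p$, so it is a form mod $N/p$. By Lemma \ref{forms}, it satisfies the same hypothesis as $T$, with $r^{O(1)}$ in place of $r$ and a bounded multiple of $q$ in place of $q$. The induction hypothesis completes the proof.
\end{proof}

\section{Proof of the inverse theorem}\label{sec-main}

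We first obtain a polynomial on an extension.

\begin{proposition}\label{cover}
Let $f\colon(\Z/q\Z)^n\to\C$ be $1$-bounded with $\|f\|_{U^{k+1}}\ge e^{-r}$. Then there are a multiple $q'=O(1)$ of $q$ and $P\in\Poly_{\le k}((\Z/q'\Z)^n)$ such that the pullback of $f$ has correlation at least $\exp(-r^{O(1)})$ with $e(P)$.
\end{proposition}

\begin{proof}
We induct on $k$. The case $k=1$ is Fourier analysis. For $k\ge2$, apply Proposition \ref{stepA} with $Y=X$, $j=k-1$, $F_y(x)=f(x+y)$ and $\Phi_y=0$. In this case $w(h,\xi)$ is the squared modulus of the Fourier coefficient of $\Delta_{h_1}\cdots\Delta_{h_{k-1}}f$ at $\xi$. Thus $\E_h\max_\xi w(h,\xi)\ge\|f\|_{U^{k+1}}^{2^{k+1}}$. The conclusion of the proposition says that $\Lambda(f,L)\ge\exp(-r^{O(1)})$ for a $k$-form $L$ mod $q$.

By Theorem \ref{sym}(ii) and Lemma \ref{forms}(i), the same bound holds with $L$ replaced by a symmetric form $S$. By Lemma \ref{forms}(iii), $S=\nabla^kP_0$ on $(\Z/k!q\Z)^n$, and on this group
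\[
\|fe(-P_0)\|_{U^k}^{2^k}=\Lambda(f,S)\ge\exp(-r^{O(1)}).
\]
Now apply the induction hypothesis to $fe(-P_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $G=\bigoplus_{i=1}^n\Z/m_i\Z$ with $m_i\mid m$. Pulling $f$ back to $(\Z/m\Z)^n$ does not change its Gowers norms. Apply Proposition \ref{cover}, and then Theorem \ref{descent} with the modulus $q'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ergodic}]
Write $\mathrm X=(X,\mu,T)$. By Pr\"ufer's theorem, $\Gamma$ is an increasing union of finite direct summands $\Gamma_n$. The quantity $\|f\|_{U^{k+1}(\mathrm X)}^{2^{k+1}}$ is the iterated limit of the averages of $\int\Delta_{h_1}\cdots\Delta_{h_{k+1}}f\,d\mu$ over $h_i\in\Gamma_{n_i}$. These averages are nonincreasing in each $n_i$, since the average over $h_i$ is the squared norm of a conditional expectation. So for every $n$, the function $\gamma\mapsto f(T^\gamma x)$ has $U^{k+1}(\Gamma_n)$ norm at least $e^{-O(r)}$ on a set of $x$ of measure at least $e^{-O(r)}$.

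By Theorem \ref{main}, we can choose $P_x\in\Poly_{\le k}(\Gamma_n)$ measurably so that
\[
\operatorname{Re}\int\E_{\gamma\in\Gamma_n}f(T^\gamma x)e(-P_x(\gamma))\,d\mu(x)\ge\exp(-r^{O(1)}).
\]
Extend $P_x$ to $\Gamma$ using a projection onto $\Gamma_n$. Let $\nu_n$ be the law of $(T^\gamma x,P_x(\gamma+\cdot))$ on $X\times\Poly_{\le k}(\Gamma)$, with $\gamma\in\Gamma_n$ uniform. It is $\Gamma_n$-invariant and has first marginal $\mu$.

The group $\Poly_{\le k}(\Gamma)$ is compact and metrizable. So a subsequence of $\nu_n$ converges against all products of a bounded measurable function on $X$ and a continuous function on this group. The limit $\nu$ is $\Gamma$-invariant, and $\operatorname{Re}\int f(x)e(-P(0))\,d\nu\ge\exp(-r^{O(1)})$. As $\mathrm X$ is ergodic, almost every ergodic component of $\nu$ has marginal $\mu$. We choose one that satisfies the same inequality. The function $(x,P)\mapsto P(0)$ is a polynomial of degree at most $k$ on it.
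\end{proof}

\appendix

\section{Polynomials and multilinear forms}\label{app-basic}

The facts in this appendix are standard, or are simple variants of standard facts.

\begin{lemma}[Polynomials]\label{poly}\leavevmode
\begin{itemize}
\item[(i)] A composition of maps of degrees at most $d$ and $d'$ has degree at most $dd'$. A product of two such ring-valued maps has degree at most $d+d'$.
\item[(ii)] Every map from an abelian $p$-group of order $O(1)$ to an abelian $p$-group of exponent $O(1)$ has degree $O(1)$.
\item[(iii)] If $G$ is $m$-torsion, $P\in\Poly_{\le d}(G)$ and $P(0)=0$, then $m^dP=0$. The $p$-primary component of $P$ factors through the Sylow $p$-subgroup of $G$.
\item[(iv)] Let $t\colon G\to U$ have degree at most $d$, where $G$ is finite and $U$ is a $p$-group of exponent $O(1)$ with $r$ generators. Then each nonempty fibre of $t$ has density at least $e^{-O(r)}$.
\item[(v)] If $F$ has degree at most $d$ on $\Z^N$, then
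\[
F(1_J)=\sum_{K\subset J,\,|K|\le d}\ \sum_{J'\subset K}(-1)^{|K\setminus J'|}F(1_{J'})\qquad\text{for all }J\subset[N].
\]
\end{itemize}
\end{lemma}

\begin{proof}
For (i), see \cite{am}. Part (ii) holds because the augmentation ideal of a finite $p$-group over $\Z/p^b\Z$ is nilpotent.

For (iii), the identity $0=\partial_{mh}=m\partial_h+\binom m2\partial_h^2+\cdots$ shows that multiplication by $m$ lowers the degree of a nonconstant polynomial. A polynomial from a group of order prime to $p$ to a $p$-group is constant, since its top derivative is multilinear.

For (iv), embed $U$ in $(\Z/p^b\Z)^r$. By (i) and (ii), the indicator of a fibre is an $\F_p$-valued map of degree $D=O(r)$. Suppose it is nonzero at $x$. Then for each $h\in G^{D+1}$ it is nonzero at one of the points $x+\epsilon\cdot h$ with $0\ne\epsilon\in\{0,1\}^{D+1}$. These points are uniformly distributed, so the fibre has density at least $2^{-D-1}$.

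Part (v) is M\"obius inversion, since the inner sum is a $|K|$-fold difference of $F$.
\end{proof}

\begin{lemma}[Twisted averages]\label{twist}
Let $f\colon G\to\C$ be $1$-bounded and let $T\colon G^k\to\T$ be multilinear.
\begin{itemize}
\item[(i)] We have $\Lambda(f,T)\ge0$, and the average does not decrease if each $h_i$ is restricted to a subgroup. In particular, for any homomorphism $\iota\colon G'\to G$ there is $x_0$ with $\Lambda(f(x_0+\iota(\cdot)),\iota^*T)\ge\Lambda(f,T)$.
\item[(ii)] If each $b_i(h)$ is $1$-bounded and independent of $h_i$, then
\[
\Big|\E_{x,h}\,\Delta_{h_1}\cdots\Delta_{h_k}f(x)\,e(-T(h))\prod_ib_i(h)\Big|\le\Lambda(f,T)^{1/2^k}.
\]
\item[(iii)] For $j\ge1$, there is a $1$-bounded $f'$ with $\Lambda(f',jT)\ge\Lambda(f,T)^j$.
\item[(iv)] If $g$ is a transposition, then $\bias(gT-T)\ge\Lambda(f,T)^8$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix all the $h_i$ but one. Let $u$ be the corresponding derivative of $f$, and let $\xi\in\hat G$ be the corresponding slice of $T$. The average over $x$ and over the remaining variable in a subgroup $H$ is $\sum_{\eta\in\xi+H^\perp}|\hat u(\eta)|^2$. This gives (i).

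For (iii), take $f'(x)=\prod_{l\le j}f(x+a_l)$ and average over the $a_l$. This replaces $|\hat u(\xi)|^2$ by the $j$-fold convolution of $|\hat u|^2$ at $j\xi$, which is at least $|\hat u(\xi)|^{2j}$. Now use Jensen's inequality.

For (ii), fix $x$. The Gowers--Cauchy--Schwarz inequality bounds the average by the box norm of $f(x+h_1+\dots+h_k)e(-T(h))$, and this norm is $\Lambda(f,T)^{1/2^k}$.

Part (iv) is the symmetry argument of Green--Tao and Samorodnitsky \cite{gt-u3,sam}. By Jensen's inequality we may fix the other slots and assume that $k=2$. Fixing $x$, we have
\[
|\E_{a,b}\,b_1(a)b_2(b)b_3(a+b)e(-T(a,b))|\ge\Lambda(f,T)
\]
for some $1$-bounded $b_i$. Apply Cauchy--Schwarz to duplicate $b$, substitute $a=z-b-b'$, and fix $z$. Then $e(T(b,b')-T(b',b))$ has correlation at least $\Lambda(f,T)^2$ with a product of $1$-bounded functions of $b$ and of $b'$. Now apply (ii) with $f=1$.
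\end{proof}

Parts (i) and (ii) of the next lemma show that having rank $r^{O(1)}$ is equivalent to having bias at least $\exp(-r^{O(1)})$. In particular this property does not depend on the modulus. For a qualitative version of (ii) on general abelian groups, see \cite{eberhard}.

\begin{lemma}[Forms]\label{forms}
Let $k\ge2$ and $N\mid q$. Let $T,E,S$ be $k$-forms mod $N$, and let $f$ be $1$-bounded on $(\Z/q\Z)^n$.
\begin{itemize}
\item[(i)] If $E$ has rank at most $s$, then $\Lambda(f,T+E)\ge(N^{-2s}\Lambda(f,T))^{2^k}$.
\item[(ii)] If $\bias(T)\ge e^{-r}$, then $T$ has rank $r^{O(1)}$.
\item[(iii)] If $S$ is symmetric, then $S=\nabla^kP$ for some $P\in\Poly_{\le k}((\Z/k!q\Z)^n)$. On this group, $\Lambda(fe(-P),T-S)=\Lambda(f,T)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), expand $e(E)$ as a Fourier series in the values of the $2s$ factors, and apply Lemma \ref{twist}(ii).

For (ii), induct on $N$, and take a prime $p\mid N$. The bias of $T$ is the probability that $T(h_1,\dots,h_{k-1},\cdot)=0$, so $T\bmod p$ has bias at least $e^{-r}$. By Theorem \ref{q-rank} it is a sum of $r^{O(1)}$ products. Lift these to a form $E$ mod $N$. Then $T-E$ is a form mod $N/p$, and it has bias at least $\exp(-r^{O(1)})$ by (i). Apply the induction hypothesis.

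For (iii), lift $S$ to a symmetric integer form $\tilde S$, and take $P(x)=\tilde S(x,\dots,x)/(k!N)$.
\end{proof}

\section{Quoted results}\label{app-quoted}

The first two results are taken from 2026 preprints.

\begin{theorem}[Jamneshan--Shalom--Tao \cite{jst2}]\label{q-jst}
For $k,m\ge1$ and $\delta>0$ there is $\varepsilon>0$ with the following property. If $G$ is a finite $m$-torsion abelian group and $f\colon G\to\C$ is $1$-bounded with $\|f\|_{U^{k+1}(G)}>\delta$, then $|\E\, fe(-P)|>\varepsilon$ for some $P\in\Poly_{\le k}(G)$.
\end{theorem}

A \emph{Freiman multihomomorphism} is a map on a subset of a product of groups that respects all additive quadruples contained in a row.

\begin{theorem}[Mili\'cevi\'c \cite{mil-qp}]\label{q-mil}
Let $p$ be any prime, and let $G_1,\dots,G_j,H$ be finite-dimensional $\F_p$-vector spaces. A Freiman multihomomorphism into $H$, defined on a subset of $G_1\times\dots\times G_j$ of density at least $e^{-r}$, agrees with a multiaffine map on a set of density at least $\exp(-r^{O_{p,j}(1)})$.
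\end{theorem}

\begin{theorem}[Gowers--Green--Manners--Tao \cite{ggmt}]\label{q-pfr}
If $A$ is a finite nonempty subset of a $q$-torsion abelian group and $|A+A|\le K|A|$, then $A$ is covered by $(2K)^{O_q(1)}$ cosets of a subgroup of size at most $|A|$.
\end{theorem}

\begin{theorem}[Janzer \cite{janzer}, Mili\'cevi\'c \cite{mil-rank}]\label{q-rank}
For $k\ge2$, a $k$-form on $\F_p^n$ with bias at least $e^{-r}$ has rank at most $r^{O_{p,k}(1)}$.
\end{theorem}

Chen and Ye \cite{cy} have improved this to a linear bound, which we do not need.

\begin{theorem}[Blatter--Draisma--Rupniewski \cite{bdr}]\label{q-bdr}
Fix $p$ and $k$. The $k$-forms on finite-dimensional $\F_p$-vector spaces are well-quasi-ordered by pullback along linear maps. That is, every infinite sequence of such forms has an infinite subsequence in which each term is a pullback of all the later ones.
\end{theorem}

\end{document}
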